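\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\title{Zeros of Orthogonal Polynomials and Polynomial Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\ord}{\mathrm o}
\newcommand{\Ord}{\mathcal O}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\dd}{\,\mathrm d^2}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{abstract}
To every polynomial curve we attach, by a mountain pass formula, a probability measure on a finite connected graph in its interior. We show that this measure is the limiting distribution of the zeros of the orthogonal polynomials of the corresponding normal matrix model, and we give their strong asymptotics everywhere off the graph. The area is arbitrary, but the cut-off has to satisfy an explicit inequality, which cannot be omitted.

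For a fixed potential and small area, the inequality holds and the graph is a tree. This proves a conjecture of Elbau. The conjecture does not extend to all areas: there are nearly circular polynomial curves for which the graph contains a closed loop.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
The eigenvalues of a large random normal matrix with the potential
\begin{equation}\label{e:V}
V(z)=\frac1{t_0}\left(|z|^2-2\RE W(z)\right),\qquad W(z)=\sum_{k=1}^{d+1}t_kz^k,
\end{equation}
fill a domain, the droplet, with area $\pi t_0$ and exterior harmonic moments $t_k$. This was observed in \cite{KKMWZ}. P.~Elbau and G.~Felder \cite{EF} proved it for small $t_0$, after confining the eigenvalues to a compact cut-off $D$, and a general theory of droplets was given in \cite{HM}. In \cite{E}, Elbau went on to study the zeros of the orthogonal polynomials for the weight $\e^{-NV}$ on $D$. He identified their limiting density with the jump of the Schwarz function of the boundary of the droplet, on the hypothesis that the limit is carried by a tree \cite[Theorem 5.3]{E}. He conjectured that, for $W\ne0$, some subsequence always satisfies this hypothesis \cite[Conjecture 5.4]{E}. Even for $W=t_3z^3$, his result rests on neglecting certain error terms.

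Later work took two directions. P.~Bleher and A.~Kuijlaars \cite{BK} replaced the planar orthogonality by an orthogonality on contours. The zeros of the polynomials so obtained were found by Riemann--Hilbert methods for the cubic monomial \cite{BK}, for all monomials \cite{KL}, and for a real cubic plus linear potential \cite{BS}. For the planar polynomials themselves, H.~Hedenmalm and A.~Wennman \cite{HW,H} obtained complete expansions for very general potentials, but only outside the droplet and in a shrinking neighbourhood of its boundary, where there are no zeros. In the interior, results are known for special weights which reduce to contour orthogonality, notably Gaussian weights with point charges \cite{BBLM,LY,KKL}. To our knowledge, the conjecture has remained open for the potentials \eqref{e:V} of degree greater than two.

Our aim is to treat the planar polynomials for arbitrary $W$. For every polynomial curve other than a circle we construct a probability measure $\sigma$ on a finite connected graph $\Sigma$ which has the same exterior potential as the droplet (Proposition \ref{p:graph}). It is thus a positive mother body measure in the sense of \cite{Sh}. Under an inequality for the cut-off, and with no restriction on the area, we prove strong asymptotics on $\C\setminus\Sigma$ and the convergence of the full sequence of zero distributions to $\sigma$ (Theorem \ref{t:main}). For fixed $W$ and $D$ and small $t_0$, the inequality holds and $\Sigma$ is a tree (Theorem \ref{t:tree}). This proves Elbau's conjecture and removes the hypothesis from his theorem. For the cubic and the quartic monomial we reach the critical area (Theorem \ref{t:cubic}).

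One would like to have a tree, independent of the cut-off, whenever the droplet is bounded by a polynomial curve. Both parts of this statement are false: $\Sigma$ may contain a closed loop (Theorem \ref{t:loop}), and a cut-off which does not affect the droplet may affect the zeros (Proposition \ref{p:cutoff}). We do not determine the limit for cut-offs violating our inequality, nor the lowest degree in which loops occur.

The proof writes the polynomial as a Laplace-type integral of its Cauchy transform. For a point \emph{inside} the droplet, all saddle points of this integral lie \emph{outside}, where the Cauchy transform is under control. The use of this transform goes back to A.~Its and L.~Takhtajan \cite{IT} and is central in \cite{H}. Integral formulas which carry exterior information into the interior were used for Bergman polynomials in \cite{MD}, and competing exponentials determine the zeros of Appell polynomials in \cite{BG}.

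Section 1 fixes the notation. In Section 2 we construct $\sigma$, in Section 3 we prove the asymptotics, and in Section 4 we study the shape of $\Sigma$.

\section{The model}
\subsection{Polynomial curves}
Let $W$ be as in \eqref{e:V} with $d\ge1$ and $t_{d+1}\ne0$, and let $\gamma$ be a polynomial curve with exterior harmonic moments $t_k$ whose interior $\Omega$ has area $\pi t$. This means that $\gamma$ is the image of the unit circle under a map
\[ h(\omega)=r\omega+\sum_{j=0}^da_j\omega^{-j},\qquad r>0,\quad a_d\ne0, \]
which is univalent on a neighbourhood of $|\omega|\ge1$, and that, with the notation $w=h^{-1}$ and $f^*(\omega)=\overline{f(1/\bar\omega)}$, the Schwarz function $S=h^*\circ w$ satisfies $S(z)=W'(z)+t/z+\Ord(z^{-2})$ at infinity.

By Cauchy's formula, $\frac1\pi\int_\Omega(z-s)^{-1}\dd s$ equals $\bar z-W'(z)$ in $\Omega$ and $S(z)-W'(z)$ outside (compare \cite[Lemma 4.2]{E}). So, for a suitable constant, the subharmonic $C^1$ function
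\[ \Phi(z)=\RE W(z)+\frac1\pi\int_\Omega\log|z-s|\dd s+\mathrm{const} \]
equals $\frac12|z|^2$ on $\bar\Omega$ and has the gradient $\nabla\Phi=\bar S$ outside. We put
\[ R(z)=\tfrac12|z|^2-\Phi(z). \]

Let $L$ be the Laurent polynomial with $L'+t/\omega=h^*h'$, normalised so that $\RE L=\frac12|h|^2$ on the unit circle and $L(w(z))-W(z)$ is real at $z=\infty$. With $H(\omega)=\RE L(\omega)+t\log|\omega|$, we have
\begin{equation}\label{e:L}
L+L^*=hh^*,\qquad\text{and}\qquad\Phi=H\circ w\quad\text{outside }\Omega.
\end{equation}
The function $\frac12|z|^2-H(w(z))$ vanishes to second order on $\gamma$ and has Laplacian $2$. Near $\gamma$ it is therefore the square of a real analytic function $\nu$ which agrees to first order with the signed distance from $\gamma$, taken positive outside.

\begin{definition}
A compact set $D$ is an admissible cut-off if $\bar\Omega$ lies in its interior and $R>0$ on $D\setminus\bar\Omega$.
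\end{definition}
This is the strict form of the variational conditions which make the normalised area of $\Omega$ the equilibrium measure of $\frac{t_0}tV$ on $D$. No regularity of $\partial D$ is assumed.

\subsection{Orthogonal polynomials}
Let $q_n=q_{n,N}$ be the orthonormal polynomials, with positive leading coefficients, in $L^2(D,\e^{-NV}\dd z)$. We write $\|\cdot\|$ for the norm of this space and $\sigma_{n,N}$ for the normalised counting measure of the zeros of $q_n$. We set
\[ t=xt_0,\qquad\hbar=\frac{t_0}N,\qquad f_n=q_n\e^{W/\hbar}, \]
and always take the limit $N\to\infty$ with $n=xN+\Ord(1)$. Thus $\kappa=n-t/\hbar$ stays bounded. This includes the limit considered in \cite{E}.

\section{The mother body of a polynomial curve}
\subsection{Mountain passes}
\begin{definition}
A landscape is a continuous superharmonic function $\phi:\C\to(-\infty,\infty]$ with a point $o$, its peak, such that
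\begin{enumerate}
\item $\phi$ has a strict local maximum at $o$ and is finite and $C^1$ elsewhere,
\item $\phi$ has finitely many other critical points, its saddles, and is harmonic near each of them,
\item for some $\rho$, every point with $|\zeta|\ge\rho$ is joined to infinity by a path along which $\phi$ does not decrease.
\end{enumerate}
The height $u$ is the infimum of those $c<\phi(o)$ for which the component of $o$ in $\{\phi>c\}$ is bounded. The basin $B$ is the component of $o$ in $\{\phi>u\}$, and the passes are the saddles on $\partial B$. A non-degenerate saddle is called simple.
\end{definition}

A bounded component of a set $\{\phi>c\}$ lies in the disc $|\zeta|<\rho$ and contains a local maximum, which can only be $o$. Hence $u$ is finite, $B$ is bounded, $\phi\le\phi(o)$ on $B$, and
\begin{equation}\label{e:join}
\text{if $\zeta\in B$ and $u<c<\phi(\zeta)$, then $\zeta$ is joined to $o$ in $\{\phi>c\}$.}
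\end{equation}

\begin{lemma}\label{l:pass}
There is at least one pass. Of the sectors of $\{\phi>u\}$ meeting at a pass, exactly one belongs to $B$. Every pass lies on a path from $o$ to infinity on which $\phi>u$ except at the pass.
\end{lemma}
\begin{proof}
Without a pass, $\bar B$ would have a bounded neighbourhood with $\phi<u$ on its boundary, contrary to the definition of $u$. If two sectors belonged to $B$, a closed curve through the pass on which $\phi\ge u$ would enclose points with $\phi<u$, contrary to the minimum principle. The remaining sectors, of which there is at least one, therefore lie in unbounded components of $\{\phi>u\}$, and (3) gives the path.
\end{proof}

\begin{lemma}\label{l:stable}
Let $\phi$ be a landscape and $\mathcal U$ a neighbourhood of $\bar B$. Let $\phi_k$ be landscapes whose peaks $o_k$ tend to $o$, which converge to $\phi$ in $C^1$ on compact subsets of $\mathcal U\setminus\{o\}$, and which are harmonic on a fixed neighbourhood of the passes of $\phi$. Then $u_k\to u$, every neighbourhood of $\bar B$ contains $\bar B_k$ for large $k$, and the passes of $\phi_k$ accumulate only at passes of $\phi$.

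If all passes $\zeta_j$ of $\phi$ are simple and $\zeta_{j,k}$ is the saddle of $\phi_k$ near $\zeta_j$, then $u_k=\max_j\phi_k(\zeta_{j,k})$ for large $k$.
\end{lemma}
\begin{proof}
By the minimum principle, there is an $\varepsilon>0$ with $\phi_k>u+\varepsilon$ on a fixed disc around $o$ for large $k$. For $c>u$ close to $u$, we have $\phi_k\le c+\ord(1)$ on the boundary of $\{\zeta\in B\,|\,\phi(\zeta)>c\}$. This gives $\varlimsup u_k\le u$. Together with \eqref{e:join} for $\phi_k$, it also shows:
\begin{equation}\label{e:outside}
\text{if $\eta_k\to\eta\in\mathcal U\setminus\bar B$ and $\phi(\eta)>u$, then $\eta_k\notin B_k$ for large $k$.}
\end{equation}
Through each pass $\zeta_j$ runs an arc in $\mathcal U$ from $o$ to such a point $\eta$, on which $\phi>u$ except at $\zeta_j$. Started at $o_k$, this arc has to leave $B_k$, so $u_k$ is at least the minimum of $\phi_k$ on it. Hence $u_k\to u$. If $\zeta_j$ is simple, we can move the arc slightly so that it follows the line of steepest ascent through $\zeta_{j,k}$, and get $u_k\ge\phi_k(\zeta_{j,k})$.

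Let $\mathcal U'$ be a compact neighbourhood of $\bar B$ in the interior of $\mathcal U$ with no critical point on its boundary. If points of $B_k$ converged to $\eta\in\partial\mathcal U'$, then $\phi(\eta)\ge u$. Moving them a fixed small distance in the direction $\nabla\phi(\eta)$ would keep them in $B_k$ and contradict \eqref{e:outside}. So $B_k\subset\mathcal U'$ for large $k$. A limit of passes of $\phi_k$ is then a critical point in $\bar B$ with value $u$, that is, a pass. Since $u_k$ is the value of $\phi_k$ at a pass, the last claim follows.
\end{proof}
Only the restriction of $\phi$ to $\mathcal U$ was used. The lemma therefore also holds if $\phi$ is merely given on $\mathcal U$, as a landscape composed with a conformal map.

\subsection{The graph of a polynomial curve}
For $z\in\Omega$, we consider
\begin{equation}\label{e:phi}
\phi_z(\zeta)=\RE(z\bar\zeta)-\Phi(\zeta)=\tfrac12|z|^2-\tfrac12|\zeta-z|^2+R(\zeta).
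\end{equation}
Its only critical point in $\bar\Omega$ is the strict maximum $\zeta=z$. The others are the points
\[ \zeta=h(1/\bar\omega)\quad\text{with}\quad h(\omega)=z. \]
All roots $\omega$ lie in the unit disc, so different roots give different saddles, and these lie outside $\bar\Omega$. By \eqref{e:L}, the critical value is $H(\omega)$. The saddle is simple if the root is, and then the gradient of $H(\omega)$ as a function of $z$ is $\zeta$.

At infinity, $\phi_z$ behaves like $-\RE(t_{d+1}\zeta^{d+1})$, and so do its derivatives. From a distant point we can thus ascend along a circle to a local maximum on that circle, and then radially. So $\phi_z$ is a landscape. We denote its height by $u(z)$ and its basin by $B_z$, and we set $u=\Phi$ outside $\Omega$.

\begin{proposition}\label{p:graph}
The function $u$ is continuous and subharmonic, and
\[ \sigma=\frac1{2\pi t}\triangle u \]
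is a probability measure without point masses which has, outside $\Omega$, the same logarithmic potential as the normalised area of $\Omega$. Its support $\Sigma\subset\Omega$ is a finite connected graph with analytic edges.

The function $w$ extends from the exterior of $\gamma$ to a holomorphic function on $\C\setminus\Sigma$ with $h(w(z))=z$ and $u=H\circ w$. The jump $\delta S$ of $S=h^*\circ w$ across the edges satisfies
\[ \RE(\delta S\ud z)=0,\qquad\ud\sigma=\frac{|\delta S|}{2\pi t}\,|\mathrm dz|. \]
\end{proposition}
\begin{proof}
By Lemma \ref{l:stable}, $u$ is continuous in $\Omega$. Near a point $z_0$ which is not one of the finitely many critical values of $h$, the lemma also gives
\begin{equation}\label{e:max}
u(z)=\max_jH(\omega_j(z)),
\end{equation}
where the $\omega_j$ are the branches of $h^{-1}$ belonging to the passes at $z_0$. So $u$ is subharmonic in $\Omega$. As the gradients in \eqref{e:max} are distinct, $u$ is harmonic near such a $z_0$ exactly if there is only one pass.

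Let now $z\to z_0\in\gamma$. At distance $s$ from $z_0$ on the outer normal, $\phi_{z_0}=\frac12|z_0|^2+\frac12s^2+\Ord(s^3)$. For fixed small $s$ and $z$ near $z_0$, the value of $\phi_z$ at this point exceeds $\phi_z(z)$, so the point is not in $B_z$. The path to it from $z$ via $z_0$ shows that $u(z)\to\frac12|z_0|^2$. If $B_z$ kept meeting a small circle around $z_0$ free of critical points of $\phi_{z_0}$, a fixed step uphill would give points of $B_z$ with $\phi_z>\phi_z(z)$. Hence $\bar B_z$ shrinks to $z_0$, the only pass is $h(1/\overline{w(z)})$, and $u=H\circ w$ near $\gamma$. It follows that $u$ is subharmonic on $\C$ and that $\Sigma$ is a compact subset of $\Omega$. Since $u=\Phi$ outside $\Omega$ and $u$ is finite, $\sigma$ has the stated mass and potential, and no point masses.

Away from $\Sigma$ and the critical values, the unique pass defines $w$. It is holomorphic and locally bounded, so it extends over the critical values not in $\Sigma$.

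Let $Z\subset\Omega$ consist of the critical values and of the points at which two roots have the same value of $H$. Near any $z_0\in\Omega$, the roots are holomorphic in some fractional power of $z-z_0$, and the differences of their values of $H$ are non-constant harmonic functions of this variable. So $Z$ is a locally finite graph with analytic edges, and $\Sigma\subset Z$. On either side of an edge, $u$ is given by one branch of $h^{-1}$. If the two branches agree, $u$ is harmonic across the edge. Otherwise the whole edge lies in $\Sigma$, and the continuity of $u$ and the jump of its normal derivative give the formulas for $\delta S$. Isolated points are removable, so $\Sigma$ is a finite union of closed edges.

Finally, the mass enclosed by a Jordan curve in $\C\setminus\Sigma$ is
\[ \frac1{2\pi t}\IM\oint S\ud z=\frac1{2\pi t}\IM\oint\mathrm d\big(L(w)+t\log w\big), \]
which is an integer. No such curve can therefore separate $\Sigma$, and $\Sigma$ is connected.
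\end{proof}

\subsection{The monomial case}
Let $m\ge1$. We compute the passes for two families of landscapes:
\begin{enumerate}
\item[(a)] the $\phi_z$, $z\in\Omega$, of the curve $h(\omega)=r\omega+a\omega^{-m}$ with $r>ma>0$. Here $W=t_{m+1}z^{m+1}$, $a=(m+1)t_{m+1}r^m$ and $t=r^2-ma^2$ \cite[Section 5.3]{E};
\item[(b)] the functions $\phi_z(\zeta)=\RE\big(z\bar\zeta-\frac1{m+1}\zeta^{m+1}\big)-\log|\zeta|$, $z\in\C$, with peak $0$. Here we set $r=a=1$.
\end{enumerate}
The saddles are the points $\zeta=h(\omega)$ in case (a) and $\zeta=\omega$ in case (b), where
\[ \bar z=k(\omega):=r\omega^{-1}+a\omega^m. \]
On the positive axis, $k$ has its minimum $z_*$ at $\rho_*=(r/ma)^{1/(m+1)}$. Let $\Sigma_0$ be the star $\{z\,|\,z^{m+1}\in[0,z_*^{m+1}]\}$.

\begin{lemma}\label{l:star}
For $z\notin\Sigma_0$ there is one pass, and it is simple. On the open arms of $\Sigma_0$ there are two simple passes. At a tip there is one pass, given by a double root. For $z=0$ there are $m+1$ simple passes, equally spaced on a circle.

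For $0<z<z_*$ the passes have $0<|\arg\omega|<\frac\pi{m+1}$, and for $z\ge z_*$ the pass has $0<\omega\le\rho_*$.
\end{lemma}
\begin{proof}
The function $\phi_z(\zeta)-\RE(z\bar\zeta)$ is invariant under the reflections in the walls of the chamber $\mathcal C=\{0\le\arg\zeta\le\frac\pi{m+1}\}$, and we may assume $z\in\mathcal C$. We use the classical device of polarisation. Folding the plane onto $\mathcal C$ by the reflections does not decrease $\phi_z$, and increases it at every point not lying in a common chamber with $z$. If a pass were such a point, folding the path of Lemma \ref{l:pass} would give a path from the peak to infinity on which $\phi_z>u$, which is impossible. So every pass lies in a common chamber with $z$. In case (a), $h$ respects the chambers.

Following the boundary of $\mathcal C$, we see from the argument principle that $k$ maps its interior conformally onto the half-plane $-\frac\pi{m+1}<\arg<\frac{m\pi}{m+1}$ slit along $[z_*,\infty)$. The upper wall is mapped bijectively, with $k'\ne0$, onto the boundary line, and the positive axis covers the slit twice. Unless $z\in[z_*,\infty)$, there is thus exactly one solution $\omega\in\mathcal C$, and it is simple. By symmetry, the passes are this saddle and its images under the symmetries fixing $z$.

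For $z=z_*$, the only solution is the double root $\rho_*$. For $z>z_*$, there are two solutions $\rho_1<\rho_*<\rho_2$. The saddle given by $\rho_2$ is a local maximum of $\phi_z$ on the real axis. Its two ascending sectors are therefore mirror images, and the symmetric set $B_z$ contains both or neither. By Lemma \ref{l:pass}, it is not a pass.
\end{proof}

\section{The orthogonal polynomials in the continuum limit}
\subsection{The general result}
\begin{theorem}\label{t:main}
Let $\gamma$ be as in Section 1, and let $D$ be an admissible cut-off such that
\begin{equation}\label{e:C}
\phi_z(\zeta)-2R(\zeta)<u(z)\quad\text{for all $z\in\Sigma$ and $\zeta\in\partial D\cap\bar B_z$.}
\end{equation}
Then, with a suitable branch of the square root,
\begin{equation}\label{e:asymptotics}
q_{n,N}(z)=(2\pi^3\hbar)^{-\frac14}\sqrt{w'(z)}\,w(z)^n\,\e^{(L(w(z))-W(z))/\hbar}\,(1+\ord(1))
\end{equation}
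uniformly outside every neighbourhood of $\Sigma$. In particular, every neighbourhood of $\Sigma$ contains all zeros of $q_{n,N}$ for large $N$, and $\sigma_{n,N}$ converges weakly to $\sigma$.
\end{theorem}
Condition \eqref{e:C} is void if the closed basins $\bar B_z$, $z\in\Sigma$, lie in the interior of $D$. By \eqref{e:phi}, it also holds if
\begin{equation}\label{e:C'}
|z|^2-2u(z)<\dist(z,\partial D)^2\quad\text{for all }z\in\Sigma.
\end{equation}

\subsection{The exterior domain}
In this subsection $D$ is any admissible cut-off. We set $c_\hbar=(2\pi^3\hbar)^{-1/4}$ and
\[ \Psi(\zeta)=\frac{\e^{-W(\zeta)/\hbar}}\pi\int_D\frac{\overline{q_n(s)}\,\e^{-NV(s)}}{\zeta-s}\dd s. \]
This is a continuous function with
\begin{equation}\label{e:dbar}
\bar\partial\Psi=1_D\,\overline{f_n}\,\e^{-|\zeta|^2/\hbar}.
\end{equation}

The weight $\psi=\frac{n-2}t(\Phi-\RE W)$ is subharmonic. On compact sets it equals $(\Phi-\RE W)/\hbar+\Ord(1)$ and has Lipschitz constant $\Ord(1/\hbar)$. We have $\e^{-NV}\le C\e^{-2\psi}$ on $D$, and the two sides are comparable on $\bar\Omega$. By H\"ormander's theorem \cite[Theorem 4.4.2]{Ho}, for bounded $g$ with compact support there is a solution of $\bar\partial v=g$ with $\int|v|^2\e^{-2\psi}(1+|z|^2)^{-2}\le\int|g|^2\e^{-2\psi}$. It satisfies
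\begin{equation}\label{e:hormander}
v(z)=\Ord(z^{n-2})\text{ at infinity},\qquad\|v\|^2\le C\int|g|^2\e^{-2\psi}\dd z.
\end{equation}

\begin{lemma}\label{l:bounds}
On every compact set, $|f_n|\le C\hbar^{-1}\e^{\Phi/\hbar}$ and $|\Psi|\le C\hbar^{-1}\e^{-\Phi/\hbar}$.
\end{lemma}
\begin{proof}
The mean value inequality on discs of radius $\hbar$ gives $|q_n|^2\e^{-NV}\le C\hbar^{-2}$ on $\bar\Omega$. The maximum principle for $\log|q_n|-\frac nt(\Phi-\RE W)$ outside $\Omega$ then gives the first bound.

For the second, let $\chi$ be one on the disc of radius $\hbar$ around $\zeta$ and zero outside the disc of radius $2\hbar$, with $|\nabla\chi|\le C/\hbar$. Solve $\bar\partial v=\bar\partial\chi/(\zeta-s)$ by \eqref{e:hormander}, so that $\|v\|\le C\hbar^{-1}\e^{-\psi(\zeta)}$. Then $(1-\chi)/(\zeta-s)+v$ is a polynomial in $s$ of degree less than $n$, and so
\[ \pi\e^{W(\zeta)/\hbar}\Psi(\zeta)=\int_D\left(\frac{\chi(s)}{\zeta-s}-v(s)\right)\overline{q_n(s)}\,\e^{-NV(s)}\dd s. \]
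We estimate the first term with $|q_n|\e^{-NV}\le C\hbar^{-1}\e^{-\psi}$ and the second by $\|v\|$.
\end{proof}

The next lemma is the leading order of the expansions in \cite{HW,H}. Since these are stated without a cut-off, we include a proof, which uses their method of correcting an approximate solution.

\begin{lemma}\label{l:exterior}
Formula \eqref{e:asymptotics} holds uniformly outside every neighbourhood of $\bar\Omega$, and $f_n\Psi\to w'/(\pi w)$ uniformly on compact subsets of $\C\setminus\bar\Omega$.
\end{lemma}
\begin{proof}
Let $A=c_\hbar\sqrt{w'}\,w^n\e^{(L(w)-W)/\hbar}$. It is holomorphic and free of zeros on a neighbourhood of $\C\setminus\Omega$, and it grows like a positive multiple of $z^n$. On a small collar $|\nu|\le2\varepsilon$ contained in $D$,
\begin{equation}\label{e:gauss}
|A|^2\e^{-NV}=c_\hbar^2\,|w'|\,|w|^{2\kappa}\e^{-2\nu^2/\hbar}.
\end{equation}
On compact subsets of $D\setminus\bar\Omega$, the left-hand side is exponentially small.

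Let $\chi$ be a smooth function which is one on and outside the curve $\nu=-\varepsilon$, and zero on and inside the curve $\nu=-2\varepsilon$. Solve $\bar\partial v=A\bar\partial\chi$ by \eqref{e:hormander}. Then $\|v\|$ is exponentially small, and $\tilde q=\chi A-v$ is a polynomial of degree $n$ with positive leading coefficient. By \eqref{e:gauss} and $\oint_\gamma|w'||\mathrm dz|=2\pi$, we have $\|\tilde q\|=1+\Ord(\sqrt\hbar)$, and $|\tilde q|^2\e^{-NV}\dd z$ converges weakly to the harmonic measure $|w'||\mathrm dz|/2\pi$ on $\gamma$.

Let $p$ be a polynomial of degree less than $n$. Since $p/A$ vanishes at infinity, $\oint(p/A)\ud w/w=0$ on each curve $\nu=s$. On this curve, $\mathrm dw/(\ii w)=(1+\Ord(s))|w'||\mathrm dz|$, and $\mathrm d^2z=(1+\Ord(s))|\mathrm dz|\ud s$. Writing $p\bar A=(p/A)|A|^2$ and using \eqref{e:gauss}, we get
\[ \left|\int_{|\nu|\le\varepsilon}p\bar A\,\e^{-NV}\dd z\right|\le C\int_{|\nu|\le\varepsilon}|\nu|\,|pA|\,\e^{-NV}\dd z\le C\sqrt\hbar\,\|p\|. \]
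So the projection of $\tilde q$ onto the polynomials of lower degree has norm $\Ord(\sqrt\hbar)$, and therefore $\|q_n-\chi A\|=\Ord(\sqrt\hbar)$. By \eqref{e:gauss}, there is an $s\in[0,\sqrt\hbar]$ with $\oint_{\nu=s}|q_n/A-1|^2|\mathrm dz|=\Ord(\hbar)$. Cauchy's formula for the exterior of this curve gives the first claim.

Since $(q_n(\zeta)-q_n(s))/(\zeta-s)$ has degree less than $n$ in $s$,
\[ f_n(\zeta)\Psi(\zeta)=\frac1\pi\int_D\frac{|q_n(s)|^2\e^{-NV(s)}}{\zeta-s}\dd s. \]
The density converges weakly to the harmonic measure, whose Cauchy transform is $w'/w$. Away from $\bar\Omega$ it is uniformly exponentially small by Lemma \ref{l:bounds}. This gives the second claim.
\end{proof}

\subsection{The proof of Theorem \ref{t:main}}
For $z\in\Omega$, let
\[ g(\zeta)=f_n(\zeta)\,\e^{(z-\zeta)\bar\zeta/\hbar}. \]
Then $g(z)=f_n(z)$ and $\hbar\bar\partial g=(z-\zeta)g$, and by Lemma \ref{l:bounds},
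\begin{equation}\label{e:g}
|g|\le C\hbar^{-1}\e^{(\phi_z-2R)/\hbar}
\end{equation}
on compact sets. Let $G\ni z$ be a bounded domain with piecewise $C^1$ boundary, and let $\chi$ be a smooth function with support in $D$ which is one near $z$. The Cauchy--Pompeiu formula for $\chi g$ reads
\begin{equation}\label{e:pompeiu}
\begin{split}
f_n(z)&=\frac1{\pi\hbar}\int_{G\cap D}g\dd\zeta+\frac1{2\pi\ii}\oint_{\partial G}\frac{\chi g}{\zeta-z}\ud\zeta\\
&\qquad-\frac1\pi\int_{G\cap D}\left(\frac{\bar\partial\chi}{\zeta-z}+\frac{1-\chi}\hbar\right)g\dd\zeta.
\end{split}
\end{equation}
By \eqref{e:dbar} and Green's theorem, the first term is the complex conjugate of
\begin{equation}\label{e:I}
I(z)=\frac1{2\pi\ii\hbar}\oint_{\partial G}\Psi(\zeta)\,\e^{\bar z\zeta/\hbar}\ud\zeta,
\end{equation}
whose integrand is bounded by $C\hbar^{-1}\e^{\phi_z/\hbar}$.

By Lemma \ref{l:stable}, the inequality in \eqref{e:C} persists for all $z$ in a neighbourhood of $\Sigma$. Let $z_0\notin\Sigma$ be a point of this neighbourhood which is not a critical value of $h$. It has a single pass $\zeta_0$, which is simple. Apart from a corner at $\zeta_0$, the boundary of $B_{z_0}$ is a regular level curve. In a local coordinate with $\phi_{z_0}=u(z_0)+\RE\xi^2$, the basin occupies one of the two sectors $\RE\xi^2>0$. Pushing $\partial B_{z_0}$ slightly outwards, and letting it follow the line $\RE\xi=0$ near $\zeta_0$, we obtain a domain $G\supset B_{z_0}$ with $\phi_{z_0}<u(z_0)$ on $\partial G\setminus\{\zeta_0\}$. For $z$ near $z_0$, we adjust $\partial G$ so that it crosses the pass of $\phi_z$ along the line of steepest descent. All estimates below are then uniform in $z$.

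Take $G$ close enough to $B_{z_0}$, and $\chi=1$ on $D$ except very near $\partial D$. Then \eqref{e:C} gives $\phi_z-2R<u(z)-c$, for some $c>0$, wherever the last integrand in \eqref{e:pompeiu} is non-zero. The same inequality holds on $\partial G\cap D$, because $R\ge0$ on $D$, and $R(\zeta_0)>0$ if $\zeta_0\in D$. By \eqref{e:g}, the last two terms in \eqref{e:pompeiu} are exponentially smaller than $\e^{u(z)/\hbar}$. So is the part of \eqref{e:I} away from the pass.

The pass lies outside $\bar\Omega$. Near it, Lemma \ref{l:exterior} gives
\[ \Psi(h(\omega))=\frac{1+\ord(1)}{\pi c_\hbar}\,\omega^{-n-1}h'(\omega)^{-\frac12}\e^{-L(\omega)/\hbar}. \]
In the variable $\omega$, the integral \eqref{e:I} thus has the phase $\Theta=\bar zh-L-t\log\omega$, with $\Theta'=(\bar z-h^*)h'$. At the pass $\omega=1/\bar w$, where $w=w(z)$, we have by \eqref{e:L}
\[ \bar zh(\omega)-L(\omega)=\overline{L(w)},\qquad\Theta''(\omega)=\omega^{-2}h'(\omega)\overline{h'(w)}. \]
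The imaginary part of $\Theta$ is constant on the line of steepest descent, so Laplace's method applies to the amplitude as it stands. With $\sqrt{2\pi\hbar}/(2\pi^2\hbar c_\hbar)=c_\hbar$, it yields
\[ \overline{I(z)}=\pm c_\hbar\,w^nh'(w)^{-\frac12}\e^{L(w)/\hbar}(1+\ord(1)), \]
with a sign independent of $N$. This has modulus of order $c_\hbar\e^{u(z)/\hbar}$, so \eqref{e:asymptotics} holds near $z_0$.

Now take an arbitrarily small open neighbourhood $\mathcal U$ of $\Sigma$ whose boundary avoids the critical values of $h$. The functions $f_n/(c_\hbar w^n\e^{L(w)/\hbar})$ are holomorphic on $\C\setminus\Sigma$ and at infinity, and on $\partial\mathcal U$ they converge uniformly to a square root of $w'$. By the maximum principle, they do so on $\C\setminus\mathcal U$. This proves \eqref{e:asymptotics}.

The subharmonic functions $\hbar\log|f_n|$ are locally uniformly bounded above and converge to $u$ off the null set $\Sigma$, hence in $L^1_{\mathrm{loc}}$. Taking Laplacians gives $\sigma_{n,N}\to\sigma$.\qed

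\subsection{The influence of the cut-off}
Admissibility alone does not suffice, whatever the potential.

\begin{proposition}\label{p:cutoff}
From every admissible cut-off $D_0$ one can remove an open disc $T$ so that $D=D_0\setminus T$ is admissible and no subsequence of $\sigma_{n,N}$ converges to $\sigma$.
\end{proposition}
\begin{proof}
Choose $z\in\Omega$ so close to $\gamma$ that $\bar B_z$ lies in the interior of $D_0$ and has one simple pass. Take $G$ as above, with $\bar G$ in the interior of $D_0$. The basin crosses $\gamma$, where $R=0$. So it contains a point $b\notin\bar\Omega$ close to $\gamma$ with
\[ \phi_z(b)-2R(b)>u(z),\qquad\alpha:=S(b)-\bar b\ne0. \]
After moving $z$ slightly, we may assume that $\beta=z-b$ satisfies $\alpha\beta\notin(-\infty,0]$. Let $T$ be the disc of small radius $\varepsilon$ around $b$. The Cauchy--Pompeiu formula for $g$ on $G$, with \eqref{e:g} and \eqref{e:I}, gives
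\[ f_n(z)=\Ord(\hbar^{-2}\e^{u(z)/\hbar})+\frac1{\pi\hbar}\int_Tg\dd\zeta,\qquad\frac1{\pi\hbar}\int_Tg\dd\zeta=\frac1{2\pi\ii}\oint_{\partial T}\frac{g\ud\zeta}{z-\zeta}. \]
On $\partial T$, put $\zeta=b+\varepsilon s$ and $\bar\zeta=\bar b+\varepsilon/s$. The integrand becomes holomorphic in $s$, and by Lemma \ref{l:exterior} its phase is
\[ \theta_0+\varepsilon(\alpha s+\beta/s)+\Ord(\varepsilon^2),\qquad\RE\theta_0=\phi_z(b)-2R(b). \]
On the circle $s=\sqrt{\beta/\alpha}\,\e^{\ii\vartheta}$, we have $\alpha s+\beta/s=2\sqrt{\alpha\beta}\cos\vartheta$. Its real part has a single non-degenerate maximum, which is a simple saddle. For small fixed $\varepsilon$, the saddle point method therefore gives
\[ \lim\hbar\log|f_n(z)|=\RE\theta_0+\Ord(\varepsilon)>u(z). \]
On the other hand, Lemma \ref{l:exterior} confines the zeros to a bounded set and determines the leading coefficient of $q_n$. If $\sigma_{n,N}\to\sigma$ along a subsequence, the upper semicontinuity of the logarithm would give $\varlimsup\hbar\log|f_n(z)|\le u(z)$ along it.
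\end{proof}

\section{The shape of the graph}
\subsection{Curves with small area}
\begin{lemma}\label{l:small}
Let $D$ be a compact neighbourhood of the origin. Suppose that either
\begin{enumerate}
\item $W\ne0$ is fixed, $t_1=0$, $|t_2|<\frac12$, and $|z|^2>2\RE W(z)$ on $D\setminus\{0\}$, or
\item $W=tP$ for a fixed polynomial $P$ of degree at least three with $P(0)=P'(0)=0$.
\end{enumerate}
Then for small $t$ the curve $\gamma$ exists, $D$ is admissible, and \eqref{e:C} holds. As $t\to0$, the coefficients of $h/\sqrt t$ converge to those of the centred ellipse with area $\pi$ and second harmonic moment $\lim t_2$.
\end{lemma}
\begin{proof}
The proof of \cite[Theorem 2.5]{E} applies the inverse function theorem at the limiting moments. For small $t$ it gives a polynomial curve with $h(\omega)=r\omega+\sum_jr^j\alpha_j\omega^{-j}$, where $\alpha_j=(j+1)\bar t_{j+1}+\Ord(r^2)$ and $t=(1-4|t_2|^2)r^2+\Ord(r^4)$. This proves the existence and the convergence.

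Consequently, $R(h(\omega))/t$ converges with all derivatives, on compact subsets of $|\omega|\ge1$, to the corresponding function of the ellipse. The latter is positive for $|\omega|>1$ (see the proof of \cite[Proposition 4.3]{E}). As $R=\nu^2$ just outside $\gamma$, we get $R>0$ for $1<|\omega|\le K$, for any fixed $K$ and small $t$. In both cases, $|z|^2-2\RE W\ge c|z|^2$ on $D$ for some $c>0$. Hence
\[ 2R(\sqrt t\,y)/t\ge c|y|^2-2\log|y|-C>0 \]
for $\sqrt t\,y\in D$ and large $|y|$. So $D$ is admissible.

Outside $\Omega$ we have $|S-W'|\le2\sqrt t$, so all saddles satisfy $W'(\zeta)=\Ord(\sqrt t)$. They are therefore bounded in case (1) and of size $\Ord(t^{-1/4})$ in case (2). Almost everywhere in $\Omega$, the gradient of $u$ is a saddle. Since $u=\frac12|z|^2$ on $\gamma$ and $\Omega$ has diameter $\Ord(\sqrt t)$, we get $u=\Ord(t^{1/4})$ on $\Omega$, and \eqref{e:C'} follows.
\end{proof}

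\subsection{Elbau's conjecture}
The assumptions in case (1) are those of \cite[Theorem 4.1]{E}, under which the conjecture was made.

\begin{theorem}\label{t:tree}
Let $W$ and $D$ be as in case (1) of Lemma \ref{l:small}. There is a $\delta>0$ such that for all $0<t_0<\delta$ and $x\in(0,1]$ the conclusions of Theorem \ref{t:main} hold and $\Sigma$ is a tree.

If $t_{m+1}$ is the first non-vanishing moment, then $t^{-m/(m+1)}\Sigma$ converges for $t\to0$ to a regular star with $m+1$ arms.
\end{theorem}
\begin{proof}
By Lemma \ref{l:small} and Proposition \ref{p:graph}, only the shape of $\Sigma$ is in question. After a rotation, $t_{m+1}>0$. Let $\lambda=\sqrt t$ if $m=1$, and let $\lambda>0$ solve $(m+1)t_{m+1}\lambda^{m+1}=t$ if $m\ge2$. We consider the landscapes
\[ \zeta\mapsto t^{-1}\phi_{tz/\lambda}(\lambda\zeta). \]
For $m=1$, they converge to the family (a) of Section 2.3 for an ellipse. For $m\ge2$, the domain $\Omega/\lambda$ shrinks to the origin and $\lambda\Omega/t$ exhausts the plane. After adding constants depending only on $t$, the landscapes then converge to the family (b). In both cases Lemma \ref{l:stable} applies, also along sequences of converging points $z$. We denote the rescaled heights and graphs by $u_t$ and $\Sigma_t$.

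By Lemma \ref{l:star}, there is a single simple pass for small $t$ on any compact set of points $z$ disjoint from $\Sigma_0$, so $\Sigma_t$ avoids this set. The functions $u_t$ converge locally uniformly to a limit which is not harmonic near any point of $\Sigma_0$. So $\Sigma_t$ comes close to every point of $\Sigma_0$. Being connected, $\Sigma_t$ converges to $\Sigma_0$ in the Hausdorff metric.

Suppose that $\C\setminus\Sigma_t$ has a bounded component $O_t$ for a sequence $t\to0$. The $\varepsilon$-neighbourhoods of $\Sigma_0$ have connected complements, so all limit points of the sets $O_t$ lie in $\Sigma_0$. Passing to a subsequence, we choose $z_t\in O_t$ with $z_t\to z_0\in\Sigma_0$.

Assume first that $z_0$ is not a tip. On a fixed disc around $z_0$, we have $u_t=\max_jH_{j,t}$. Here the $H_{j,t}$ are harmonic, and their gradients are as close as we like to the passes $\zeta_j$ of the limit at $z_0$, if the disc and $t$ are small. We may assume that the maximum at $z_t$ is attained for $j=1$. By Lemma \ref{l:star}, $\zeta_1$ is a vertex of the convex hull of the $\zeta_j$. So there is an open set of directions $e$ with $\RE(\bar e(\zeta_1-\zeta_j))>0$ for all $j\ne1$, and we choose one with $z_0+se\notin\Sigma_0$ for small $s>0$. On the segment $z_t+se$, $0<s\le s_0$, with $s_0$ independent of $t$, the function $H_{1,t}$ is strictly the largest. The segment thus lies in $O_t$. Its end point converges to $z_0+s_0e\notin\Sigma_0$, a contradiction.

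Now let $z_0$ be a tip. For $z$ near $z_0$, every pass is one of the two saddles $\zeta_\pm$ near the double saddle of the limit. There, the rescaled Schwarz function has one simple critical point, whose critical value we call $\bar b_t$. On a fixed disc around $z_0$ we then have
\[ \overline{\zeta_+-\zeta_-}=(z-b_t)^{1/2}A_t(z), \]
where $b_t\to z_0$ and the holomorphic functions $A_t$ converge to a function without zeros. Integrating, we find that the two critical values differ by $\RE\xi_t(z)^{3/2}$, where $\xi_t$ is a conformal coordinate centred at $b_t$ which converges as $t\to0$. Near $z_0$, the graph $\Sigma_t$ is therefore contained in the three arcs $\RE\xi_t^{3/2}=0$. The open set $O_t$ meets, and hence contains, one of the three sectors into which they divide a disc $|\xi_t|<s_0$ of fixed radius. The limit points of these sectors fill a set with interior points, again a contradiction.

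So for small $t$ the connected graph $\Sigma$ has connected complement, and it is a tree.
\end{proof}

\subsection{A graph with a loop}
The proof just given depends on the passes being in convex position. If they are not, a loop can appear, although the droplet is almost a disc.

\begin{theorem}\label{t:loop}
There is a polynomial $P$ with $P(0)=P'(0)=0$ and the following property. For every compact neighbourhood $D$ of the origin and all small $t_0$, the potential
\[ V(z)=\frac1{t_0}|z|^2-2\RE P(z) \]
has a droplet bounded by a polynomial curve, $D$ is admissible, and $\sigma_{N,N}$ converges to a measure whose support contains a closed curve.
\end{theorem}
\begin{proof}
The landscape $\frac14\RE\xi^4-\log|\xi|$ is a rotation of (b) with $m=3$ and $z=0$. It has height $\frac14$ and the four simple passes $\xi^4=1$, and its basin lies in the unit disc. The map $\zeta=\e^{2\xi}-1$ is univalent for $|\xi|<\frac\pi2$. Let $K$ be the image of $|\xi|\le\frac32$. On the closed Jordan domain $K$, the landscape becomes
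\[ \phi^0(\zeta)=-\RE p_0(\zeta)-\log|\zeta|,\qquad p_0=\log(\xi/\zeta)-\tfrac14\xi^4, \]
with $p_0$ holomorphic near $K$. The passes are
\[ b_0=\e^{-2}-1,\qquad b_1=\e^2-1,\qquad b_{2,3}=\e^{\pm2\ii}-1. \]
Since $\cos2<\e^{-2}<\e^2$, the point $b_0$ lies in the interior of the triangle $b_1b_2b_3$. By Lemma \ref{l:stable} and the remark after it, there is an $\eta>0$ with this property: if a landscape has its peak in $|\zeta|<\eta$, and is harmonic and $\eta$-close to $\phi^0$ on $K\cap\{|\zeta|\ge\eta\}$, then its height is the largest of its four critical values near the $b_j$.

For $p$ close to $p_0$ and small $y$, let $H_j(y)$ be the critical value near $b_j$ of
\begin{equation}\label{e:model}
\RE(y\bar\zeta-p(\zeta))-\log|\zeta|.
\end{equation}
For $p=p_0$, we have $H_j(y)=\frac14+\RE(y\bar b_j)+\Ord(|y|^2)$. We can therefore fix a small $s>0$ such that
\begin{equation}\label{e:circle}
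H_0(y)<\max_{j\ge1}H_j(y)\quad\text{for }|y|=s.
\end{equation}
Passing to $p=p_0+\varepsilon\xi$ changes $H_j(0)$ by $-\varepsilon\RE\xi(b_j)+\Ord(\varepsilon^2)$, and $\xi(b_0)=-1$. For small $\varepsilon>0$, we thus keep \eqref{e:circle} and obtain
\begin{equation}\label{e:centre}
H_0(0)>\max_{j\ge1}H_j(0).
\end{equation}
By Runge's theorem, both inequalities also hold for a polynomial $p$ of degree at least three. We make all these choices so that \eqref{e:model} is $\frac\eta2$-close to $\phi^0$ on $K$ for $|y|\le s$.

Set $P(\zeta)=p(\zeta)-p(0)-p'(0)\zeta$, $t=t_0$ and $W=tP$. For small $t$, Lemma \ref{l:small} and Theorem \ref{t:main} give the droplet and the convergence $\sigma_{N,N}\to\sigma$. The points $z=t(y-\overline{p'(0)})$, $|y|\le s$, lie in $\Omega$. After adding constants depending only on $t$, the landscapes $\phi_z/t$ converge to \eqref{e:model}, locally uniformly for $\zeta\ne0$ and uniformly in $y$. For small $t$, their height is hence the maximum of four harmonic functions of $y$ with distinct gradients, which satisfy \eqref{e:circle} and \eqref{e:centre}.

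The set on which the function belonging to $b_0$ is strictly the largest is open, non-empty and relatively compact in $|y|<s$. On this set $u$ is harmonic, and on its boundary $u$ is not differentiable. So $\C\setminus\Sigma$ has a bounded component.
\end{proof}
For small $t_0$, these potentials satisfy the assumptions on the moments and on $D$ in \cite[Theorem 4.1]{E}, as well as its conclusion. Thus the smallness of the area in Theorem \ref{t:tree} cannot be replaced by the validity of that conclusion.

\subsection{Application}
For monomials, Lemma \ref{l:star} shows that $\Sigma=\Sigma_0$ in the whole subcritical range $r>ma$. In low degree we can verify \eqref{e:C} in all of this range.

\begin{theorem}\label{t:cubic}
Let $W=t_{m+1}z^{m+1}$ with $t_{m+1}>0$ and $m\le3$, and let $h(\omega)=r\omega+a\omega^{-m}$ with $r>ma$ be the corresponding curve. Then the closed disc of radius $\ell=h(\rho_*)$ around the origin is admissible. For every admissible cut-off containing it, the conclusions of Theorem \ref{t:main} hold with $\Sigma=\Sigma_0$.
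\end{theorem}
For $m=2$ the range is $0<t<1/(72t_3^2)$. For $m=2,3$, the planar polynomials hence have the same limiting zero distribution as the polynomials of \cite{BK,KL} for all areas below the critical one.
\begin{proof}
For $\zeta=h(\omega)$, we have $\zeta S(\zeta)=r^2+a^2+ar(\omega^{m+1}+\omega^{-m-1})$. The derivative of $R$ with respect to $\arg\zeta$ is $\IM(\zeta S)$, which is positive in the interior of $\mathcal C\setminus\bar\Omega$. On the positive axis, $R$ vanishes up to $h(1)$. Beyond, its derivative is $h(\rho)-k(\rho)$, which is positive for $1<\rho\le\rho_*$, since $h$ increases and $k$ decreases there. As $\bar\Omega$ lies in $|\zeta|\le h(1)<\ell$, the disc is admissible.

We claim that the passes satisfy $\RE\zeta\le\ell$ for $0<z<h(1)$. For $z\ge z_*$, this is contained in Lemma \ref{l:star}. For $z<z_*$, the pass has $\omega=\rho\e^{\ii\theta}$ with $0<|\theta|<\frac\pi{m+1}$, and $\IM k(\omega)=0$ means
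\[ \left(\frac\rho{\rho_*}\right)^{m+1}=\frac{m\sin\theta}{\sin m\theta}. \]
With $c=\cos\theta$, the right-hand side is $1$, $1/c$ and $3/(4c^2-1)$ for $m=1,2,3$. In each case it lies between $1$ and $c^{-m-1}$. For $m=3$, this is the inequality $(3c^2-1)(c^2-1)\le0$, valid because $c^2>\frac12$. So $\rho\ge\rho_*$ and $\rho\cos\theta\le\rho_*$, and
\[ \RE\zeta=r\rho\cos\theta+a\rho^{-m}\cos m\theta\le\ell. \]
Along the real axis $u'=\RE\zeta$. Hence $u(z)-\ell z$ does not increase on $[0,h(1)]$, and there
\[ u(z)-\ell z\ge\tfrac12h(1)^2-\ell h(1)>-\tfrac12\ell^2. \]
This says $z^2-2u(z)<(\ell-z)^2$, and \eqref{e:C'} follows by symmetry.
\end{proof}

\end{document}
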